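\documentclass[reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\title[Differentiable structures at almost every scale]{Measurable Differentiable Structures:\\ a Zero--One Law and Poincar\'e Inequalities\\ at Almost Every Scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\epsilon}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\lip}{\operatorname{lip}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cst}{\mathcal{C}}

\begin{document}

\begin{abstract}
Gong characterised the doubling metric measure spaces on which Rademacher's theorem holds by an inequality between pointwise Lipschitz constants and derivations. We weaken the hypothesis of this theorem and strengthen its conclusion. With no doubling assumption, either Rademacher's theorem holds, or some $1$-Lipschitz function $f$ has $\Lip[f]=1$ on a set of positive measure where $\lip[f]$ and all derivations of $f$ vanish.

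In the first case we prove that a Poincar\'e-type inequality holds, at almost every point, at all but an arbitrarily small proportion of scales. As a consequence, Lipschitz maps into any Banach space with the Radon--Nikod\'ym property are almost everywhere differentiable along a set of scales of density one. Known examples show that exceptional scales do occur.
\end{abstract}

\maketitle

\section{Introduction}

In 1999 Cheeger \cite{Cheeger} extended Rademacher's theorem to metric spaces that carry a doubling measure and a Poincar\'e inequality. Cheeger and Kleiner \cite{CK} later showed that, on such spaces, one can also differentiate Lipschitz maps into Banach spaces with the Radon--Nikod\'ym property (RNP).

Two questions have guided much of the work since then. The first asks how little must be assumed in order to differentiate real-valued functions. The second asks how much of the Poincar\'e inequality, and of the vector-valued theory, can be recovered from that conclusion alone. This paper contributes to both.

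\subsection{Differentiability and Derivations}

Throughout, $(X,d)$ is a complete separable metric space and $\mu$ is a finite Borel measure on $X$. Measures that are finite on bounded sets reduce to this case, after multiplication by a positive continuous weight. Completeness can be dropped from the results that do not mention compact sets, by passing to the completion.

Open and closed balls are written $B(x,r)$ and $\bar B(x,r)$. The Lipschitz constant of $f$ is $L(f)$, and $\Lip_b(X)$ is the space of bounded Lipschitz functions. For a map $f$ into a Banach space, put
$$
\osc_r[f](x) \;:=\; \sup_{y\in B(x,r)}\frac{\|f(y)-f(x)\|}{r},
$$
and let $\lip[f](x)$ and $\Lip[f](x)$ be its lower and upper limits as $r\to0$.

\begin{defn}
A Borel set $Y\subset X$ and a Lipschitz map $\xi:X\to\R^n$, $n\geq0$, form a {\em chart} if, for every Lipschitz $f:X\to\R$ and a.e.\ $x\in Y$, there is a unique $Df(x)\in\R^n$ with
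$$
\Lip[f-Df(x)\cdot\xi](x)\;=\;0.
$$
We say that $X$ supports a {\em measurable differentiable structure} if countably many charts cover almost all of $X$.
\end{defn}

As in \cite{Bate}, we impose no uniform bound on the dimensions $n$. For doubling measures such a bound is automatic \cite{Gong}, \cite{Schioppa1}.

\begin{defn}[Weaver \cite{Weaver}]
A {\em derivation} is a bounded linear map $\delta:\Lip_b(X)\to L^\infty(\mu)$ that satisfies $\delta(fg)=f\,\delta g+g\,\delta f$ and is weakly continuous. The latter means that $\delta f_k\to\delta f$ weak-$*$ whenever $f_k\to f$ pointwise and $\sup_k(L(f_k)+\|f_k\|_\infty)<\infty$.

A finite, possibly empty, tuple ${\bf d}=(\delta_i)_{i=1}^n$ of derivations satisfies a {\em Lip-derivation inequality} on $Y$ if there is $\Lambda\geq1$ so that, for all $f\in\Lip_b(X)$,
\begin{equation}\label{eq_lipderiv}
\Lambda^{-1}|{\bf d}f|\;\leq\;\Lip[f]\;\leq\;\Lambda|{\bf d}f|\quad\text{a.e.\ on }Y.
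\end{equation}
\end{defn}

Our starting point is the main theorem of \cite{Gong}.

\begin{thm}[Gong, 2011]\label{thm_gong}
Let $\mu$ be doubling. Then $X$ supports a measurable differentiable structure if and only if almost all of $X$ is covered by countably many sets, on each of which some linearly independent tuple of derivations satisfies \eqref{eq_lipderiv}.
\end{thm}

The hypothesis has been relaxed several times. Schioppa showed that a one-sided inequality suffices and weakened the doubling condition \cite{Schioppa1}, \cite{Schioppa2}. Bate, Eriksson-Bique, and Soultanis \cite{BES} removed doubling altogether. They require $\Lip[f](x)\leq\omega_x(|Df|_*(x))$ a.e., where $|Df|_*$ is the minimal upper gradient along curve fragments and the moduli of continuity $\omega_x$ do not depend on $f$. In a parallel development, Keith's Lip-lip condition $\Lip[f]\leq\Lambda\lip[f]$ \cite{Keith} was shown to characterise differentiability among pointwise doubling spaces, up to countable decompositions \cite{Bate}; see also \cite{Gong2}, and \cite{CKS}, \cite{Schioppa2} for the constant $\Lambda=1$. Each of these criteria asks for an estimate that is uniform in $f$.

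As for the conclusion, Bate and Li \cite{BL} characterised the spaces that differentiate all RNP-valued maps by means of a non-homogeneous Poincar\'e inequality at all small scales. Eriksson-Bique \cite{EB} proved that such spaces are covered by pieces of doubling spaces with true Poincar\'e inequalities. Real-valued differentiability does not imply these properties, by examples of Schioppa \cite{Schioppa3} and of Bate and Wald \cite{BW}. For a general differentiable structure, Caama\~no, Eriksson-Bique, and Soultanis \cite{CES} differentiate RNP-valued maps along curve fragments, which does not control their oscillation on balls.

\subsection{New Results}

We first show that no inequality needs to be assumed.

\begin{thm}\label{thm_equiv}
The following conditions on $(X,d,\mu)$ are equivalent.
\begin{enumerate}
\item $X$ supports a measurable differentiable structure.
\item Almost all of $X$ is covered by countably many Borel sets $X_m$, on each of which \eqref{eq_lipderiv} holds for a tuple of derivations that is linearly independent over $L^\infty(X_m)$.
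\item If $f\in\Lip_b(X)$ and $\delta f=0$ a.e.\ on a Borel set $A$ for every derivation $\delta$, then $\Lip[f]=0$ a.e.\ on $A$.
\item If $f\in\Lip_b(X)$, then $\Lip[f]=0$ a.e.\ on $\{\lip[f]=0\}$.
\item If $f\in\Lip_b(X)$ and $Z\subset\R$ is Lebesgue null, then $\Lip[f]=0$ a.e.\ on $f^{-1}(Z)$.
\end{enumerate}
\end{thm}

This follows from a zero--one law: where differentiability fails, the Lip-derivation and Lip-lip inequalities fail by the largest possible margin.

\begin{thm}\label{thm_zeroone}
There is a Borel partition $X=X_{\rm d}\cup X_{\rm f}$ with the following properties.
\begin{enumerate}
\item Countably many charts cover almost all of $X_{\rm d}$, and every chart meets $X_{\rm f}$ in a null set.
\item For each $\e>0$ there are a compact $K\subset X_{\rm f}$ with $\mu(X_{\rm f}\setminus K)<\e$ and a bounded $1$-Lipschitz function $f$ on $X$ so that
$$
\lip[f]=0\quad\text{and}\quad\Lip[f]=1\quad\text{at every point of }K.
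$$
Moreover $f(K)$ has Hausdorff dimension zero, and $\delta f=0$ a.e.\ on $K$ for every derivation $\delta$.
\end{enumerate}
\end{thm}

Inequality \eqref{eq_lipderiv} is infinitesimal, and its exceptional set depends on $f$. Our principal result replaces it by an inequality on balls of positive radius that holds for all $f$ at once. The {\em upper density} of $J\subset\N$ is $\limsup_n \#(J\cap[1,n])/n$.

\begin{thm}\label{thm_poincare}
Suppose that $X$ satisfies one of the conditions of Theorem \ref{thm_equiv}. Then for a.e.\ $x\in X$ and every $\e>0$ there are $C\geq1$ and a set $J\subset\N$ of upper density less than $\e$ so that
\begin{equation}\label{eq_poincare}
\osc_r[f](x)\;\leq\;\e\,L(f)\,+\,\frac{C}{\mu(B(x,r))}\int_{\bar B(x,Cr)}\Lip[f]\,d\mu
\end{equation}
holds for all Lipschitz $f:X\to\R$ and all $r=2^{-k}$ with $k\in\N\setminus J$.
\end{thm}

\begin{rmk}
For a.e.\ $x\in X_m$ and bounded $f$, the integrand can be replaced by $\chi_{X_m}|{\bf d}f|$. Indeed, at a density point of $X_m$ where $\mu$ is pointwise doubling, the complement of $X_m$ contributes at most $\e L(f)$ once $r$ is small.
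\end{rmk}

Inequality \eqref{eq_poincare} is of the same type as that of Bate and Li. It gives a version of the Cheeger--Kleiner theorem on every space with a differentiable structure.

\begin{thm}\label{thm_rnp}
Suppose that $X$ satisfies one of the conditions of Theorem \ref{thm_equiv}, and let $(Y,\xi)$ be a chart of dimension $n$. Let $V$ be a Banach space with the RNP and let $F:X\to V$ be Lipschitz. Then for a.e.\ $x\in Y$ there is a unique linear map $DF(x):\R^n\to V$ with
\begin{equation}\label{eq_cesaro}
\lim_{N\to\infty}\frac1N\sum_{k=1}^N\osc_{2^{-k}}\big[F-DF(x)\circ\xi\big](x)\;=\;0.
\end{equation}
Equivalently, the summands tend to zero along a set of indices of density one.
\end{thm}

\subsection{Regarding sharpness}

The exceptional scales cannot be removed. For each $s>2$ there is a compact Ahlfors $s$-regular space with a differentiable structure on which Lipschitz maps into $\ell^q$, $s<q<\infty$, need not be a.e.\ differentiable \cite[Thm 1.1]{BW}. So the averages in \eqref{eq_cesaro} cannot be replaced by an ordinary limit. By the argument of \S\ref{sect_rnp}, the sets $J$ in Theorem \ref{thm_poincare} cannot be taken finite either. We do not address rates of convergence.

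The class of targets in Theorem \ref{thm_rnp} is exact. Suppose that \eqref{eq_cesaro} holds a.e.\ for a Lipschitz map $F:[0,1]\to V$. Then $DF$ is a limit of averages of difference quotients, so it is bounded and strongly measurable. Testing against functionals shows that $F$ is an indefinite Bochner integral of $DF$, and so $F$ is a.e.\ differentiable.

Lastly, Theorem \ref{thm_zeroone} cannot give $\lip[f]=0$ on almost all of $X_{\rm f}$. Let $\mathcal L$ be Lebesgue measure on $[0,1]$, let $\nu$ be a singular probability measure with full support, and put $\mu=\nu\times\mathcal L+\mathcal L\times\nu$ on $[0,1]^2$. Condition (5), applied to $\mu|_{X_{\rm d}}$ and the two coordinate functions, gives $\mu(X_{\rm d})=0$. Yet a Lipschitz function with $\lip[f]=0$ a.e.\ is constant on dense families of horizontal and vertical segments, and hence is constant.

\subsection{Connections to earlier methods}

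Folding functions by a sawtooth and summing them over widely separated scales is a technique of Bate \cite[\S4]{Bate}; see also \cite{Schioppa2} and \cite{BateWALA}. Lemma \ref{lemma_uniform} is a variant of his non-differentiability criterion. Here the summands are made locally constant, which is what produces the exact values $0$ and $1$. The role of porosity was found by Bate and Speight \cite{BS}, and the facts about porous sets that we reprove go back to \cite{MMPZ}.

For Theorem \ref{thm_poincare} we assemble functions that violate \eqref{eq_poincare} into a new metric, in the spirit of \cite{BL}. The difficulty is to detect this metric by a single real-valued function. The new observation is that, if the violations occupy a positive proportion of scales, then at some of those scales the new metric has controlled volume growth. There it is detected by the distance to a random set, as in the embedding theorems of Bourgain \cite{Bourgain} and of Krauthgamer, Lee, Mendel, and Naor \cite{KLMN}. The passage to Theorem \ref{thm_rnp} follows the ideas of \cite{CK} and \cite{BL}.

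\vspace{.05in}
{\bf Plan of the Paper}.\ Section \ref{sect_prelim} collects facts about slopes, porosity, and derivations. Section \ref{sect_flex} constructs non-differentiable functions, and Section \ref{sect_zeroone} proves Theorems \ref{thm_equiv} and \ref{thm_zeroone}. Theorems \ref{thm_poincare} and \ref{thm_rnp} are proved in Sections \ref{sect_poincare} and \ref{sect_rnp}.

\section{Preliminaries}\label{sect_prelim}

We write $d_K:=\dist(\cdot,K)$. We often argue by {\em exhaustion}: if each Borel subset of $A$ of positive measure contains a set of positive measure from a given class, then countably many disjoint sets from that class cover almost all of $A$.

\subsection{Slopes}

Let $\Cst(f)$ be the open set of points near which $f$ is constant, and put
$$
S_r[f](x)\;:=\;\sup\Big\{\frac{|f(y)-f(x)|}{d(x,y)}\,:\,0<d(x,y)<r\Big\},
$$
with $\sup\emptyset=0$. For Lipschitz $f$ this is lower semicontinuous in $x$, and it decreases to $\Lip[f]$ as $r\to0$. If $g_k\to f$ pointwise, then $\liminf_kS_r[g_k]\geq S_r[f]$, and therefore
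\begin{equation}\label{eq_lsc}
\mu\big(\{S_r[f]>c\}\setminus\{S_r[g_k]>c\}\big)\;\to\;0 .
\end{equation}
Note also that $\Lip[\max(f,g)]$ and $\Lip[\min(f,g)]$ are at most $\max(\Lip[f],\Lip[g])$.

\begin{lemma}\label{lemma_select}
Let $f$ be Lipschitz, let $\Lip[f]>0$ on a Borel set $A$ of positive measure, and let $\e\in(0,1)$. There are $\theta,r_0>0$ and a compact $E\subset A$ with $\mu(E)>0$ and $\diam E<r_0$, so that
$$
(1-\e)\theta\;<\;\Lip[f]\;\leq\;S_{r_0}[f]\;\leq\;\theta\quad\text{on }E.
$$
\end{lemma}

\begin{proof}
Each point of $A$ satisfies these inequalities for some rational $\theta$ and $r_0$. One pair therefore works on a set of positive measure, and we take a small compact subset of it.
\end{proof}

\subsection{Porosity and doubling}

A measure $\nu$ is {\em pointwise doubling} if
$$
\limsup_{r\to0}\frac{\nu(B(x,2r))}{\nu(B(x,r))}<\infty\quad\text{for $\nu$-a.e.\ }x.
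$$
The Vitali covering theorem and the Lebesgue differentiation theorem hold for such measures, the latter also for Bochner integrable maps \cite[\S3.4]{HKST}. The only result that we import from the theory of differentiable structures is Keith's theorem, in the form of \cite[Cor 10.5]{Bate}. (The isolated points, which are excluded there, form a chart of dimension zero.)

\begin{thm}[Keith, Bate]\label{thm_keith}
Let $\nu$ be a finite, pointwise doubling Borel measure on $X$. If there is $\Lambda$ so that $\Lip[f]\leq\Lambda\lip[f]$ holds $\nu$-a.e.\ for each Lipschitz $f$, then $(X,d,\nu)$ supports a measurable differentiable structure.
\end{thm}

The next definition is a convenient way of saying that porous subsets are null.

\begin{defn}
A Borel set $A$ is {\em solid} if $\Lip[d_K]=0$ a.e.\ on $K$, for every nonempty compact $K\subset A$.
\end{defn}

\begin{lemma}\label{lemma_solid}
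Let $A$ be solid.
\begin{enumerate}
\item If Lipschitz functions $f,g$ agree on a compact $K\subset A$, then $\Lip[f]=\Lip[g]$ and $\lip[f]=\lip[g]$ a.e.\ on $K$.
\item The measure $\nu=\mu|_A$ is pointwise doubling.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from $|f-g|\leq L(f-g)\,d_K$.

If (2) fails, then the upper limit above is infinite on a compact $K\subset A$ of positive measure. Put $\theta=\nu(K)/(2\nu(X))$. For each $j\geq1$, the $5r$-covering lemma gives disjoint balls $B(x_i,2r_i)$ with $r_i<1/j$,
$$
\nu(B(x_i,r_i))\leq\theta2^{-j}\nu(B(x_i,2r_i)),\quad\text{and}\quad K\subset\bigcup_iB(x_i,10r_i).
$$
Remove from $K$ all the balls $B(x_i,r_i)$, for all $j$. What remains is a compact set $K'$ with $\nu(K')\geq\nu(K)/2$. Since $d_{K'}(x_i)\geq r_i$, we have $\Lip[d_{K'}]\geq1/10$ on $K'$, a contradiction.
\end{proof}

On solid sets, functions with small $\lip$ can be flattened.

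\begin{lemma}\label{lemma_flatten}
Let $A$ be solid and $\e\in(0,1)$. There is $\eta\in(0,\e)$ with the following property. If $f$ is $1$-Lipschitz and $\mu(A\cap\{\lip[f]\geq\eta\})<\eta$, then $(1-\e)f$ is a uniform limit of $1$-Lipschitz functions $h$ with $\mu(A\setminus\Cst(h))<\e$.
\end{lemma}

\begin{proof}
Put $\nu=\mu|_A$. Choose $\kappa$ so that, outside a set of $\nu$-measure less than $\e/4$, we have $\nu(\bar B(x,R))\leq\kappa\nu(\bar B(x,R/2))$ for all small $R$. Choose $N\in\N$ with $2\kappa\nu(X)/N<\e/4$ and $(1-\e)(1+2/N)\leq1$, and put $\eta=\min\{\e/4,1/(2N^2)\}$.

Outside a set of measure less than $\e/2$, each $x\in A$ has arbitrarily small radii $R$ which satisfy the doubling estimate and for which
$$
|f-f(x)|\leq w/N\ \text{ on }\bar B(x,R),\qquad w:=R/(2N).
$$
Consider the $N$ annuli $\{t-w\leq d(\cdot,x)\leq t\}$, for $t=R/2+w,\ldots,R$. No point lies in three of them, so one has $\nu$-measure at most $(2\kappa/N)\,\nu(\bar B(x,t))$. By Vitali's theorem, finitely many disjoint balls $\bar B(x_i,t_i)$ of this kind, as small as we wish, cover $A$ up to measure less than $3\e/4$. Put
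$$
\psi_i=\min\Big\{1,\frac{(t_i-d(\cdot,x_i))^+}{w_i}\Big\},\qquad g=f-\sum_i\psi_i\,\big(f-f(x_i)\big).
$$
Then $g$ is constant on each $B(x_i,t_i-w_i)$, so $\mu(A\setminus\Cst(g))<\e$. Also $\|g-f\|_\infty\leq\max_iw_i$.

If $y,z$ lie in the same ball, the formula $g-f(x_i)=(1-\psi_i)(f-f(x_i))$ gives $|g(y)-g(z)|\leq(1+1/N)\,d(y,z)$. If $y$ lies in the $i$th ball and $z$ does not, then $\psi_i(y)\leq d(y,z)/w_i$, so $|g(y)-f(y)|\leq d(y,z)/N$. The same applies with $y$ and $z$ exchanged. Hence $L(g)\leq1+2/N$, and we take $h=(1-\e)g$.
\end{proof}

\subsection{Derivations and null images}

\begin{lemma}\label{lemma_null}
If $f\in\Lip_b(X)$, $K$ is compact, and $f(K)$ is Lebesgue null, then $\delta f=0$ a.e.\ on $K$ for every derivation $\delta$.
\end{lemma}

\begin{proof}
Derivations annihilate constants. If $u\in\Lip_b(X)$ equals a constant $c$ on an open set $O$, then the Leibniz rule for the zero function $(u-c)\min\{1,d_{X\setminus O}\}$ shows that $\delta u=0$ a.e.\ on $O$. Thus $\delta u=0$ a.e.\ on $\Cst(u)$.

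Let $\theta_k(t)=\int_0^t\chi_{\{\dist(\cdot,f(K))>1/k\}}(s)\,ds$. These functions are $1$-Lipschitz and converge uniformly to the identity, and $K\subset\Cst(\theta_k\circ f)$. Weak continuity gives the claim.
\end{proof}

\section{The Case of Flexible Sets}\label{sect_flex}

The obstruction to differentiability is a supply of functions that are steep at a small scale and constant at a still smaller one.

\begin{defn}\label{defn_flex}
Let $c>0$ and $b\geq0$. A Borel set $A$ is {\em $(c,b)$-flexible} if for all $\e,r\in(0,1)$ there is a $1$-Lipschitz function $h$ with
$$
\mu(A\setminus\Cst(h))<\e\quad\text{and}\quad\mu\big(A\cap\{S_r[h]>(1-\e)c\}\big)>b-\e.
$$
Call $A$ {\em flexible} if it is $(1,\mu(A))$-flexible.
\end{defn}

\begin{rmk}\label{rmk_flex}
If $A$ is solid, then the first requirement may be replaced by $\mu(A\cap\{\lip[h]\geq\e\})<\e$. To see this, take $\eta$ from Lemma \ref{lemma_flatten} for $\e/2$, take a function satisfying the modified conditions with $\eta$ in place of $\e$, and apply that lemma together with \eqref{eq_lsc}.
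\end{rmk}

\subsection{Gluing}

\begin{lemma}\label{lemma_glue}
Let $K_1,\ldots,K_m$ be disjoint compact subsets of an open set $U$, and let $\e,r>0$. There is $\rho\in(0,r)$ with the following property. For any $1$-Lipschitz $g_1,\ldots,g_m$, there are a $1$-Lipschitz $h:X\to[0,r]$, vanishing off $U$, and a Borel set $Z$ with $\mu(Z)<\e$, so that
$$
|h(y)-h(x)|=|g_i(y)-g_i(x)|\quad\text{for }x\in K_i\setminus Z\text{ and }y\in B(x,\rho).
$$
\end{lemma}

\begin{proof}
Choose $s\in(0,r)$ so that the $3s$-neighbourhoods of the $K_i$ are disjoint and lie in $U$. Choose $\rho\in(0,s)$ with $4\rho\mu(X)/s<\e$. For $t\in[0,s)$ put $\tau_t(u)=\dist(u-t,s\Z)$ and
$$
Z_t=\bigcup_i\big\{x\in K_i:\dist\big(g_i(x)-t,\tfrac s2\Z\big)\leq\rho\big\}.
$$
A given point lies in $Z_t$ for a set of $t$ of length at most $4\rho$. So by Fubini's theorem, $\mu(Z_t)<\e$ for some $t$. Put $Z=Z_t$ and
$$
h=\max_i\,\min\{\tau_t\circ g_i,\,(3s-d_{K_i})^+\}.
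$$
Then $h=\tau_t\circ g_i$ on the $s$-neighbourhood of $K_i$. For $x\in K_i\setminus Z$, the map $\tau_t$ is an isometry on the interval of radius $\rho$ about $g_i(x)$.
\end{proof}

\begin{lemma}\label{lemma_patch}
Let $A$ be Borel and let $c,\e,r>0$. Let $\mathcal F(g)$ stand for $\Cst(g)$ throughout, or else for $\{\lip[g]<\e\}$ throughout. Suppose that each Borel subset of $A$ of positive measure contains a compact $E$ of positive measure, for which there are $1$-Lipschitz functions $g_k$ with
$$
\lim_{k\to\infty}\mu\big(E\setminus(\mathcal F(g_k)\cap\{S_\rho[g_k]>c\})\big)=0\quad\text{for every }\rho>0.
$$
Then some $1$-Lipschitz $h$ satisfies $\mu\big(A\setminus(\mathcal F(h)\cap\{S_r[h]>c\})\big)<\e$.
\end{lemma}

\begin{proof}
By exhaustion, finitely many disjoint sets $E_1,\ldots,E_m$ of this kind cover $A$ up to measure $\e/3$. Take $\rho$ from Lemma \ref{lemma_glue} for these sets, $U=X$, $\e/3$, and $r$. For each $E_i$ choose a term of its sequence whose exceptional set, for this $\rho$, has measure less than $\e/(3m)$. Now glue these functions. The identity in Lemma \ref{lemma_glue} preserves local constancy, $\lip$, and $S_\rho$.
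\end{proof}

Borel subsets of flexible sets are clearly flexible. By Lemma \ref{lemma_patch}, so are countable unions of flexible sets.

\subsection{Summation over scales}

\begin{lemma}\label{lemma_sum}
Let $A$ be $(c,b)$-flexible and let $0<\e<\min\{b,1\}$. There are a compact $K\subset A$ with $\mu(K)>b-\e$ and functions $h_j$ with $\sum_j\|h_j\|_\infty<\infty$, so that the functions
$$
f_a=\sum_{j=1}^\infty a_jh_j,\qquad a\in\{-1,1\}^\N,
$$
have the following properties.
\begin{enumerate}
\item Each $f_a$ is $1$-Lipschitz, $\lip[f_a]=0$ on $K$, and $f_a(K)$ has Hausdorff dimension zero.
\item For each $x\in K$ there are an infinite set $J\subset\N$, points $y_j\neq x$, and numbers $s_j$ so that, as $j\to\infty$ in $J$, we have $y_j\to x$, $\liminf|s_j|\geq c$, and
$$
\frac{f_a(y_j)-f_a(x)}{d(x,y_j)}-a_js_j\;\to\;0\quad\text{for every }a.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
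{\em Step 1: Construction}.\ Put $\e_j=2^{-j-2}\e$, $\sigma_0=1$, and $r_1=1/2$. Choose a compact $K_0\subset A$ with $\mu(A\setminus K_0)<\e_0$.

Given $K_{j-1}$, $\sigma_{j-1}$, and $r_j$, apply Lemma \ref{lemma_glue} to the single set $K_{j-1}$, its open $\sigma_{j-1}$-neighbourhood $U_j$, and the numbers $\e_j/2$ and $r_j$. Use it on a function given by Definition \ref{defn_flex} for $\e_j/2$ and $\rho$, and multiply the result by $1-2^{-j}$. We obtain $h_j:X\to[0,r_j]$, vanishing off $U_j$, with $L(h_j)\leq1-2^{-j}$. We also obtain compact sets $K_j,G_j\subset K_{j-1}$ with
\begin{gather*}
K_j\subset\Cst(h_j),\qquad\mu(K_{j-1}\setminus K_j)<\e_j,\\
S_{r_j}[h_j]>(1-2^{-j})^2c\ \text{ on }G_j,\qquad\mu(G_j)>b-\mu(A\setminus K_{j-1})-\e_j.
\end{gather*}
By compactness there is $\sigma_j\in(0,r_j)$ so that
\begin{itemize}
\item $h_j$ is constant on $B(x,2\sigma_j)$ for each $x\in K_j$;
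\item for each $x\in G_j$ there is a point $y_j$ with $\sigma_j<d(x,y_j)<r_j$ and $|h_j(y_j)-h_j(x)|>(1-2^{-j})^2c\,d(x,y_j)$.
\end{itemize}
The map $(h_1,\ldots,h_j)$ takes a finite number $n_j$ of values on $K_j$. Put $r_{j+1}=2^{-j-1}\sigma_jn_j^{-j}$. This completes the induction, and
\begin{equation}\label{eq_tail}
\sum_{i>j}r_i\;\leq\;2^{-j}\sigma_jn_j^{-j}.
\end{equation}
With $K_\infty=\bigcap_jK_j$ we have $\mu(G_j\cap K_\infty)\geq b-\e/2-\e_j$. So the points of $K_\infty$ that lie in infinitely many $G_j$ form a set of measure at least $b-\e/2$. Let $K$ be a compact subset of it with $\mu(K)>b-\e$.

\vspace{.05in}
{\em Step 2: The Lipschitz bound}.\ Given $y,z$, let $j$ be the first index with $h_j(y)\neq h_j(z)$; if there is none, there is nothing to prove. If $d(y,z)\geq\sigma_j$, then \eqref{eq_tail} gives
$$
\sum_i|h_i(y)-h_i(z)|\;\leq\;(1-2^{-j})\,d(y,z)+2^{-j}\sigma_j\;\leq\;d(y,z).
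$$
If $d(y,z)<\sigma_j$, then neither point lies in $U_{j+1}$, for otherwise both would lie in a ball on which $h_j$ is constant. All later $h_i$ then vanish at $y$ and $z$, and the sum is again at most $d(y,z)$.

\vspace{.05in}
{\em Step 3: Behaviour on $K$}.\ For $x\in K$ the functions $h_1,\ldots,h_j$ are constant on $B(x,\sigma_j)$. Hence $\osc_{\sigma_j}[f_a](x)\leq2^{-j}$, and $\lip[f_a](x)=0$. By \eqref{eq_tail}, $f_a(K)$ is covered by $n_j$ intervals of length $2^{1-j}n_j^{-j}$ for every $j$, so it has dimension zero.

For (2), take $J=\{j:x\in G_j\}$, the points $y_j$ of Step 1, and $s_j=(h_j(y_j)-h_j(x))/d(x,y_j)$. The terms with $i<j$ contribute nothing to the difference quotient, since $r_j\leq\sigma_{j-1}$. Those with $i>j$ contribute at most $2^{-j}$.
\end{proof}

\begin{lemma}\label{lemma_nondiff}
If countably many charts cover almost all of $A$, then $A$ is not $(c,b)$-flexible for any $c,b>0$.
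\end{lemma}

\begin{proof}
Otherwise the set $K$ of Lemma \ref{lemma_sum} meets some chart $(Y,\xi)$ in positive measure. Consider
$$
\Sigma=\Big\{(x,a)\in K\times\{-1,1\}^\N:\inf_{v\in\mathbb Q^n}\Lip[f_a-v\cdot\xi](x)=0\Big\}.
$$
This set is Borel, because $S_r[f_a-v\cdot\xi](x)$ is lower semicontinuous in $(x,a)$.

Fix $x\in K$, and pass to an infinite subset of $J$ along which $(\xi(y_j)-\xi(x))/d(x,y_j)$ converges. If $(x,a)\in\Sigma$, then $a_js_j$ converges along this subset. For independent uniform signs $a_j$, that event has probability zero. By Fubini's theorem some $f_a$ is differentiable at almost no point of $K\cap Y$, a contradiction.
\end{proof}

\section{The Zero--One Law}\label{sect_zeroone}

\subsection{The decomposition}

\begin{proof}[Proof of Theorem \ref{thm_zeroone}]
Countable unions of flexible sets are flexible, so there is a flexible set $X_{\rm f}$ of maximal measure. We take it to be empty if that measure is zero. Part (2) follows from Lemma \ref{lemma_sum}, with $c=1$ and $b=\mu(X_{\rm f})$, and from Lemma \ref{lemma_null}. By Lemma \ref{lemma_nondiff}, charts meet $X_{\rm f}$ in null sets. It remains to cover $X_{\rm d}:=X\setminus X_{\rm f}$ by charts, knowing that its flexible subsets are null.

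\vspace{.05in}
{\em Step 1: $X_{\rm d}$ is solid}.\ Let $K\subset X_{\rm d}$ be compact, put $A=K\cap\{\Lip[d_K]>0\}$, and let $\e\in(0,1)$. In any subset of $A$ of positive measure, choose $E,\theta,r_0$ by Lemma \ref{lemma_select} for $f=d_K$. If $d_E(y)<r_0$, then comparing $y$ with a nearest point of $E$ gives $d_K(y)\leq\theta\,d_E(y)$. Hence
$$
\Lip[d_E]\;\geq\;\theta^{-1}\Lip[d_K]\;>\;1-\e\quad\text{on }E.
$$
The functions $g_k=(d_E-1/k)^+$ vanish near $E$ and converge to $d_E$. By \eqref{eq_lsc} and Lemma \ref{lemma_patch}, $A$ is flexible, and so it is null.

\vspace{.05in}
{\em Step 2: The Lip-lip condition}.\ Call a Borel set a {\em Keith set} if there is $\Lambda$ so that $\Lip[f]\leq\Lambda\lip[f]$ a.e.\ on it, for every Lipschitz $f$. Remove from $X_{\rm d}$ a countable union of Keith subsets of maximal measure, and call the remainder $A$.

Let $\e\in(0,1)$. No subset of $A$ of positive measure is a Keith set. So for each such subset there is a Lipschitz $f$ with $\lip[f]<\e\Lip[f]$ on a further subset of positive measure. Inside the latter choose $E,\theta,r_0$ by Lemma \ref{lemma_select}. Then $f/\theta$ is $1$-Lipschitz on $E$; let $g$ be a $1$-Lipschitz extension of this restriction to $X$. By Step 1 and Lemma \ref{lemma_solid},
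$$
\lip[g]<\e\quad\text{and}\quad\Lip[g]>1-\e\quad\text{a.e.\ on }E.
$$
Lemma \ref{lemma_patch}, with $g_k=g$, and Remark \ref{rmk_flex} show that $A$ is flexible, and so it is null.

Thus almost all of $X_{\rm d}$ is covered by countably many solid Keith sets. By Lemma \ref{lemma_solid}, Theorem \ref{thm_keith} applies to the restriction of $\mu$ to each of them.
\end{proof}

\subsection{Differentiability induces derivations}

Suppose now that $X$ supports a measurable differentiable structure. Then $X_{\rm f}=\emptyset$. By the proof above, $X$ is solid, $\mu$ is pointwise doubling, and countably many Keith sets cover almost all of $X$.

\begin{lemma}\label{lemma_uniform}
Let $X$ support a measurable differentiable structure and let $A$ be Borel. If $f_j$ are $1$-Lipschitz, $\lip[f_j]\to0$ in measure on $A$, and $r_j\to0$, then $S_{r_j}[f_j]\to0$ in measure on $A$.
\end{lemma}

\begin{proof}
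Otherwise Remark \ref{rmk_flex} shows that $A$ is $(c,b)$-flexible for some $c,b>0$, contrary to Lemma \ref{lemma_nondiff}.
\end{proof}

On a chart $(Y,\xi)$, uniqueness of the differential of the zero function means that $v\mapsto\Lip[v\cdot\xi](x)$ is a norm for a.e.\ $x$. After rescaling $\xi$, discarding a null set, and splitting $Y$ countably, we may therefore assume that $L(\xi)\leq1$ and $\Lip[v\cdot\xi]\geq\alpha|v|$ on $Y$, for some $\alpha\in(0,1]$. Call such a chart {\em normalised}. On it,
\begin{equation}\label{eq_normal}
\alpha|Df|\;\leq\;\Lip[f]\;\leq\;|Df|\quad\text{a.e.}
\end{equation}
The map $Df$ is measurable: it lies in a given closed ball of positive radius exactly when $\Lip[f-v\cdot\xi]$ has infimum zero over the rational $v$ in that ball.

\begin{lemma}\label{lemma_weak}
Let $X$ support a measurable differentiable structure and let $(Y,\xi)$ be a normalised chart. If $u_k\to0$ pointwise and $\sup_kL(u_k)<\infty$, then $Du_k\to0$ weak-$*$ in $L^\infty(Y;\R^n)$.
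\end{lemma}

\begin{proof}
We may assume $L(u_k)\leq\alpha/2$, so that $|Du_k|\leq1/2$. If the claim fails, then a subsequence of $Du_k$ converges weakly in $L^2$ to some $\zeta\neq0$ with $|\zeta|\leq1/2$. By Mazur's lemma we may replace the $u_k$ by convex combinations of tails, and assume that $Du_k\to\zeta$ a.e. Choose $c>0$ so that $A=\{x\in Y:\alpha|\zeta(x)|>c\}$ has positive measure.

Let $\e>0$. Each subset of $A$ of positive measure contains a compact $E$ of positive measure on which $Du_k\to\zeta$ uniformly and $|\zeta-v|<\e/2$, where $v$ is one of the values of $\zeta$ on $E$. The functions $g_k=v\cdot\xi-u_k$ are $1$-Lipschitz, and for large $k$ we have $\Lip[g_k]\leq|v-Du_k|<\e$ a.e.\ on $E$. They converge pointwise to $v\cdot\xi$, and $\Lip[v\cdot\xi]>c$ on $E$.

By \eqref{eq_lsc} and Lemma \ref{lemma_patch}, some $1$-Lipschitz $h$ has $\lip[h]<\e$ and $S_\e[h]>c$ on $A$, outside a set of measure $\e$. As $\e\to0$, this contradicts Lemma \ref{lemma_uniform}.
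\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_equiv}]
Assume (1). Then (4) holds because Keith sets cover almost all of $X$. On a normalised chart let $\delta_if$ be the $i$th component of $Df$, extended by zero. Uniqueness of differentials gives linearity and the Leibniz rule. Boundedness and \eqref{eq_lipderiv} follow from \eqref{eq_normal}, and weak continuity from Lemma \ref{lemma_weak}. Testing on truncations of the components of $\xi$ shows that the $\delta_i$ are linearly independent. So (2) holds.

Clearly (2) implies (3). Lemma \ref{lemma_null}, applied to compact subsets of $f^{-1}(Z)$ with $Z$ Borel, shows that (3) implies (5). Finally, by Theorem \ref{thm_zeroone}, each of (4) and (5) forces $\mu(X_{\rm f})=0$, which gives (1).
\end{proof}

\section{The Necessity of Poincar\'e Inequalities at Most Scales}\label{sect_poincare}

We will work on a compact set $A$ for which there are $\kappa\geq2$ and $r_0>0$ with
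\begin{equation}\label{eq_doubling}
0<\mu(B(x,2r))\leq\kappa\,\mu(B(x,r))\quad\text{for }x\in A,\ 0<r\leq r_0.
\end{equation}

\subsection{A law of large numbers}

The first lemma converts averages over scales into averages over balls.

\begin{lemma}\label{lemma_lln}
Assume \eqref{eq_doubling}. Let $\varphi_m:X\to[0,1]$ vanish where $d_A\geq2^{-m-1}$, and suppose that $L(\varphi_m)\leq\Lambda2^m$ for all $m\in\N$. Then for a.e.\ $x\in A$,
$$
\limsup_{n\to\infty}\frac1n\sum_{m=1}^n\varphi_m(x)\;\leq\;\kappa^4\limsup_{m\to\infty}\frac1{\mu(B(x,2^{1-m}))}\int_{B(x,2^{1-m})}\varphi_m\,d\mu.
$$
\end{lemma}

\begin{proof}
Write $t=2^{-m}$. Changing finitely many terms, we may assume that $\varphi_m=0$ unless $4t\leq r_0$. Put
$$
w_m(x,y)=\min\{1,(2-d(x,y)/t)^+\},\qquad v_m(y)=\int w_m(x,y)\,d\mu(x),
$$
$$
\psi_m(x)=\int_{\{\varphi_m>0\}}\frac{w_m(x,y)\,\varphi_m(y)}{v_m(y)}\,d\mu(y).
$$
If $\varphi_m(y)>0$, pick $a\in A$ with $d(a,y)<t/2$. For every $x\in B(y,2t)$ we then have
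$$
v_m(y)\geq\mu(B(a,t/2))\geq\kappa^{-4}\mu(B(a,8t))\geq\kappa^{-4}\mu(B(x,2t)).
$$
So $\psi_m(x)$ is at most $\kappa^4$ times the average of $\varphi_m$ over $B(x,2t)$, and it vanishes if that ball is null. In particular $\psi_m\leq\kappa^4$. The difference $|w_m(x,\cdot)-w_m(x',\cdot)|$ is at most $d(x,x')/t$ and vanishes off $B(x,2t)\cup B(x',2t)$, so the same estimate gives $L(\psi_m)\leq2\kappa^42^m$.

It now suffices to show that the averages of $e_m:=\psi_m-\varphi_m$ tend to zero a.e. For $h\in\Lip_b(X)$, Fubini's theorem gives
\begin{align*}
\Big|\int e_mh\,d\mu\Big|&=\Big|\int_{\{\varphi_m>0\}}\frac{\varphi_m(y)}{v_m(y)}\int w_m(x,y)\big(h(x)-h(y)\big)\,d\mu(x)\,d\mu(y)\Big|\\
&\leq2^{1-m}L(h)\,\mu(X).
\end{align*}
Taking $h=e_l$ with $l\leq m$, we find $|\int e_le_m\,d\mu|=O(2^{l-m})$, and hence $\|\sum_{m\leq n}e_m\|_2^2=O(n)$. The squared $L^2$-norms of $n^{-2}\sum_{m\leq n^2}e_m$ are therefore summable, so the averages tend to zero a.e.\ along the squares. Since the $e_m$ are uniformly bounded, they do so along all integers.
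\end{proof}

\subsection{From bad scales to steep functions}

The proof of Theorem \ref{thm_poincare} is by contradiction, and has five steps:
\begin{enumerate}
\item we find balls in which \eqref{eq_poincare} fails often within a long window of scales;
\item the functions responsible define a metric $d_*\leq d$, which is infinitesimally much smaller than $d$ at most points;
\item at one of the bad scales, $d_*$ is doubling at many bad points, with a constant that does not depend on the length of the window;
\item the $d_*$-distance to a random set is steep at a fixed proportion of those points;
\item combining many balls contradicts Lemma \ref{lemma_uniform}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm_poincare}]
It suffices to treat a fixed rational $\e\in(0,1)$. For $C,k\in\N$, let $P_k(C)$ be the set of points $x$ in the support of $\mu$ at which \eqref{eq_poincare} fails, with $r=2^{-k}$, for some $f$. These sets decrease as $C$ increases. They are relatively open, because the left side of \eqref{eq_poincare} is lower semicontinuous in $x$ and the right side is upper semicontinuous. We show that, for a.e.\ $x$, the upper density of $\{k:x\in P_k(C)\}$ tends to zero as $C\to\infty$.

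Suppose not. Since $\mu$ is pointwise doubling, there are $\beta>0$ and a compact set $A$ of positive measure, satisfying \eqref{eq_doubling}, so that this upper density exceeds $\beta$ for all $x\in A$ and all $C$. Put
$$
\gamma=\frac{\beta}{2\kappa^4},\qquad M=\kappa^{24/\gamma},\qquad p=e^{-1}(1-e^{-1/M}),\qquad\kappa_\e=\kappa^{\lceil\log_2(8/\e)\rceil}.
$$
Now let $W\in\N$ be arbitrary; the constants above do not depend on it. Put $\eta=2^{-W}$, fix an integer $C\geq W\kappa\kappa_\e\eta^{-2}$, and write $P_k=A\cap P_k(C)$.

\vspace{.05in}
{\em Step 1: Rich balls}.\ Let $I_m=\{m+W+1,\ldots,m+2W\}$ and
$$
\phi_k=\big(1-\e^{-1}2^{k+2}d_{P_k}\big)^+,\qquad\varphi_m=\frac1W\sum_{k\in I_m}\phi_k,
$$
where $\phi_k=0$ if $P_k$ is empty. The averages of the first $n$ terms of $(\varphi_m)$ and of $(\phi_k)$ differ by $O(W/n)$. So on $A$ the former have upper limit greater than $\beta$.

Call $B=B(x_0,R)$ {\em rich} if $x_0\in A$, $R=2^{1-m}\leq\min\{\eta,r_0/16\}$, and
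$$
\int_{A\cap B}\varphi_m\,d\mu\;\geq\;\gamma\,\mu(B).
$$
By Lemma \ref{lemma_lln} and the density theorem, a.e.\ point of $A$ is the centre of a rich ball. Fix a rich ball $B$ until the end of Step 4. The sets $Q_k=A\cap B\cap\{\phi_k>0\}$ satisfy
\begin{equation}\label{eq_rich}
\sum_{k\in I_m}\mu(Q_k)\;\geq\;\gamma W\mu(B).
\end{equation}

{\em Step 2: A new metric}.\ Let $k\in I_m$ and $r=2^{-k}$, so that $r\leq\eta R/4$. Let $N_k$ be a maximal $(\e r/4)$-separated subset of $P_k\cap B(x_0,3R/2)$. It is finite, because $A$ is compact. For $z\in N_k$, the failure of \eqref{eq_poincare} gives a $1$-Lipschitz $f$ and a point $y\in B(z,r)$ with
$$
f(z)=0,\qquad|f(y)|>\e r,\qquad\int_{\bar B(z,Cr)}\Lip[f]\,d\mu\leq\frac{\mu(B(z,r))}{C}.
$$
Put
$$
u_{k,z}=\min\big\{|f|,\,(2r-\eta\,d(\cdot,z))^+\big\}.
$$
This function is $1$-Lipschitz and equals $|f|$ on $B(z,r)$. It vanishes off $\bar B(z,Cr)$, since $C\geq2/\eta$, and it satisfies $\Lip[u_{k,z}]\leq\max\{\Lip[f],\eta\}$. By Chebyshev's inequality and \eqref{eq_doubling},
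$$
\mu\{\Lip[u_{k,z}]>\eta\}\;\leq\;\frac{\mu(B(z,r))}{C\eta}\;\leq\;\frac{\kappa_\e}{C\eta}\,\mu(B(z,\e r/8)).
$$
For fixed $k$ the balls on the right are disjoint and lie in $B(x_0,2R)$. So the union $O_B$ of the sets on the left, over all $k\in I_m$ and $z\in N_k$, satisfies
\begin{equation}\label{eq_obstacle}
\mu(O_B)\;\leq\;\frac{W\kappa\kappa_\e}{C\eta}\,\mu(B)\;\leq\;\eta\,\mu(B).
\end{equation}
Define a metric on $X$, with open balls $B_*(x,t)$, by
$$
d_*(x,x')=\max\Big\{\eta\,d(x,x'),\ \max_{k\in I_m,\,z\in N_k}|u_{k,z}(x)-u_{k,z}(x')|\Big\}.
$$
It has three properties.
\begin{itemize}
\item[(a)] $\eta d\leq d_*\leq d$.
\item[(b)] If $g$ is $1$-Lipschitz for $d_*$, then $\Lip[g]\leq\eta$ off $O_B$.
\item[(c)] If $k\in I_m$, $r=2^{-k}$, and $x\in Q_k$, then some $y$ has $d(x,y)<2r$ and $d_*(x,y)>\e r/2$.
\end{itemize}
Here $\Lip$ is still computed with $d$. Property (a) is clear, and (b) holds because the maximum is over a finite set. For (c), note that $d(x,z)<\e r/2$ for some $z\in N_k$. Then $u_{k,z}(x)<\e r/2$, whereas $u_{k,z}(y)>\e r$ at the point $y$ chosen for $z$.

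\vspace{.05in}
{\em Step 3: A scale of controlled growth}.\ For $x\in A$ and $k\in I_m$, put
$$
q_k(x)=\frac{\mu(B_*(x,\e2^{-k}))}{\mu(B_*(x,\e2^{-k-3}))}\;\geq\;1.
$$
The product of these ratios telescopes. By (a) and \eqref{eq_doubling},
\begin{align*}
\prod_{k\in I_m}q_k(x)&\leq\bigg(\frac{\mu(B_*(x,\e2^{-m-W-1}))}{\mu(B_*(x,\e2^{-m-2W-3}))}\bigg)^{3}\\
&\leq\bigg(\frac{\mu(B(x,\e2^{-m-1}))}{\mu(B(x,\e2^{-m-2W-3}))}\bigg)^{3}\;\leq\;\kappa^{6W+6}\;\leq\;\kappa^{12W}.
\end{align*}
Hence $q_k(x)>M$ for at most $\gamma W/2$ indices $k\in I_m$. Comparing with \eqref{eq_rich}, we find $k\in I_m$ so that
$$
T:=\{x\in Q_k:q_k(x)\leq M\}\quad\text{satisfies}\quad\mu(T)\geq\frac\gamma2\,\mu(B).
$$
Fix this $k$, and put $r=2^{-k}$ and $t=\e r/8$.

\vspace{.05in}
{\em Step 4: A random set}.\ On $\Omega=\{z:d_*(z,A)<t\}$ consider the measure
$$
d\lambda(z)=\frac{d\mu(z)}{\mu(B_*(z,4t))}.
$$
Every ball $B_*(y,2t)$ has $\lambda$-measure at most $1$, because it lies in $B_*(z,4t)$ for each of its points $z$. Finitely many such balls cover $\Omega$, so $\lambda$ is finite. For $x\in T$ we also have
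$$
\lambda(B_*(x,t))\;\geq\;\frac{\mu(B_*(x,t))}{\mu(B_*(x,5t))}\;\geq\;\frac1M.
$$
Let $Z$ be a Poisson point process with intensity $\lambda$, so $Z$ is a random finite set. Put $g=\min\{d_*(\cdot,Z),2t\}$, with $g=2t$ if $Z$ is empty.

Let $x\in T$ and take $y$ from (c), so that $d_*(x,y)>4t$. The balls $B_*(x,t)$ and $B_*(y,2t)$ are disjoint. So with probability at least $p$, the set $Z$ meets the first and misses the second. In that event $g(y)-g(x)>t$, and thus $S_{2r}[g](x)>\e/16$. The quantity $S_{2r}[g](x)$ is jointly lower semicontinuous in $x$ and the points of $Z$, so Fubini's theorem applies. We may therefore fix $Z$ so that
\begin{equation}\label{eq_steep}
\mu\big(B\cap\{S_{2r}[g]>\e/16\}\big)\;\geq\;p\,\mu(T)\;\geq\;\frac{p\gamma}{2}\,\mu(B).
\end{equation}
Now put
$$
g_B=\min\big\{g,\ \eta\,(2R-d(\cdot,x_0))^+\big\}.
$$
This function is non-negative, is $1$-Lipschitz, and vanishes off $B(x_0,2R)$. By (b), $\Lip[g_B]\leq\eta$ off $O_B$. Since $2t\leq2r\leq\eta R/2$, it equals $g$ on $B(x_0,3R/2)$, and that ball contains $B(x,2r)$ for every $x\in B$.

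\vspace{.05in}
{\em Step 5: Combining the balls}.\ Apply the $5r$-covering lemma to the doubles of the rich balls. By \eqref{eq_doubling} we obtain finitely many rich balls $B_i$, with disjoint doubles, so that
$$
\sum_i\mu(B_i)\;\geq\;\frac{\mu(A)}{2\kappa^4}.
$$
The function $f_W=\max_ig_{B_i}$ is $1$-Lipschitz and equals $g_{B_i}$ on the double of $B_i$. In each ball we had $2r\leq\eta=2^{-W}$, so \eqref{eq_obstacle} and \eqref{eq_steep} give
$$
\mu\{\Lip[f_W]>2^{-W}\}\leq2^{-W}\mu(X),\qquad
\mu\{S_{2^{-W}}[f_W]>\e/16\}\geq\frac{p\gamma\,\mu(A)}{4\kappa^4}.
$$
The last bound is positive and independent of $W$. As $W\to\infty$, this contradicts Lemma \ref{lemma_uniform}.
\end{proof}

\section{The Case of Banach Space Targets}\label{sect_rnp}

We use two standard facts about a Banach space $V$ with the RNP \cite[Ch.\ III]{DU}. Its closed subspaces have the RNP, and for a finite measure $\nu$ every bounded operator $L^1(\nu)\to V$ is given by integration against an element of $L^\infty(\nu;V)$.

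\begin{proof}[Proof of Theorem \ref{thm_rnp}]
We may assume that the chart is normalised. For existence we may also assume that $V$ is separable.

\vspace{.05in}
{\em Step 1: A candidate differential}.\ For scalar $f$ write $Df=(\partial_1f,\ldots,\partial_nf)$. Given $\varphi\in L^1(Y)$, consider the linear functional
$$
\ell\;\mapsto\;\int_Y\varphi\,\partial_i(\ell\circ F)\,d\mu,\qquad\ell\in V^*.
$$
Its norm is at most $\alpha^{-1}L(F)\|\varphi\|_1$, and by Lemma \ref{lemma_weak} it is weak-$*$ sequentially continuous. Since $V$ is separable, the Krein--\v Smulian theorem shows that it is evaluation at a vector of $V$. This defines a bounded operator $L^1(Y)\to V$, which is represented by some $\partial_iF\in L^\infty(Y;V)$.

Let $DF(x):\R^n\to V$ be the linear map with columns $\partial_iF(x)$. Then $D(\ell\circ F)=\ell\circ DF$ a.e.\ on $Y$, for each $\ell\in V^*$.

\vspace{.05in}
{\em Step 2: Good scales}.\ Let $x\in Y$ be a density point of $Y$ and a Lebesgue point of $DF$, at which $\mu$ is pointwise doubling and Theorem \ref{thm_poincare} holds. Almost every point of $Y$ qualifies. Put $H=F-DF(x)\circ\xi$ and
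$$
\theta(z)=\begin{cases}\|DF(z)-DF(x)\|,&z\in Y,\\ L(H),&z\notin Y.\end{cases}
$$
By \eqref{eq_normal}, $\Lip[\ell\circ H]\leq\theta$ a.e.\ whenever $\|\ell\|\leq1$. Given $\e>0$, take $C$ and $J$ from Theorem \ref{thm_poincare}. They do not depend on the function, so we may apply \eqref{eq_poincare} to each $\ell\circ H$ and take the supremum over $\ell$. For $r=2^{-k}$ with $k\notin J$ this gives
$$
\osc_r[H](x)\;\leq\;\e\,L(H)+\frac{C}{\mu(B(x,r))}\int_{\bar B(x,Cr)}\theta\,d\mu.
$$
By the choice of $x$, the last term tends to zero with $r$. For $k\in J$ we use the trivial bound $\osc_r[H](x)\leq L(H)$. The upper limit of the averages in \eqref{eq_cesaro} is therefore at most $2\e L(H)$, and $\e$ was arbitrary.

\vspace{.05in}
{\em Step 3: Uniqueness}.\ Keith sets cover almost all of $X$. So for a.e.\ $x\in Y$ there is $\Lambda$ with $\lip[v\cdot\xi](x)\geq\alpha|v|/\Lambda$ for all rational $v$, and by continuity for all $v\in\R^n$. If two linear maps satisfy \eqref{eq_cesaro} at such a point, then their difference $T$ has $\lip[\ell\circ T\circ\xi](x)=0$ for every $\ell\in V^*$. Hence $T=0$.
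\end{proof}

\end{document}
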